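# Succinct fixed point certificates, and a quasipolynomial algorithm for concurrent stochastic games

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chatterjee, Quatmann, Schäffeler, Weininger, Winkler and Zilken certify bounds on the values of Markov decision processes (MDPs) by vectors that satisfy Bellman inequalities. We strengthen their result in two ways. First, at relative error ε their certificates can be stored in logarithmically many bits per state and checked in near-linear time. Written as fractions, they can require quadratically many bits in total. Second, we compute such certificates for concurrent stochastic reachability games in deterministic quasipolynomial time. The same algorithm approximates the values of concurrent limit-average and parity games. The best previous time bounds for these three game problems were exponential.

## 1. Introduction

### Previous results

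Chatterjee et al. [1] give sound and complete certificates for arbitrary finite MDPs. There are eight kinds: upper or lower bounds on minimal or maximal reachability probabilities or expected rewards [1, Tables 1 and 2]. Each is a vector satisfying a Bellman inequality, possibly with a ranking function, and is checked in exact rational arithmetic. A more efficient format and an extension to stochastic games are left as future work. Farkas certificates [2, 3] are a related format.

In a *concurrent stochastic game* with $n$ states, players Max and Min simultaneously choose actions $a,b$, each from at most $m$ options. The state then moves from $s$ to $t$ with probability $P(t\mid s,a,b)$. Even for reachability, near-optimal strategies can require doubly exponentially small probabilities [4]. To my knowledge, the best results on approximating the value are the following.

- **Certificates.** The problem was placed in TFNP[NP] for reachability [5], limit-average [6] and parity [7] objectives. Asadi and Chatterjee [8] recently proved membership in TFNP for reachability and limit-average objectives. They did so by showing that polynomial-size fixed point certificates *exist* for an associated discounted game.
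- **Running time.** Up to polynomial factors, the best bounds are $m^{O(n)}$ for reachability and limit-average objectives [9], and $m^{O(nd)}$ for parity objectives with $d$ priorities [7].
- **Turn-based and discounted games.** OpenAI [10] solved turn-based stochastic games in quasipolynomial time, and Soleymani and Farina [11] did the same for $\ell_\infty$-contractions. OpenAI then obtained polynomial time for $\ell_\infty$-contractions; see Fearnley [12].

The contraction algorithms cover concurrent games whose stopping probability $\lambda$ is written out in binary. The reduction from undiscounted concurrent games makes $\log(1/\lambda)$ exponential, so there they still give exponential time.

### Conventions

Logarithms are binary, and we assume $n,m\ge2$. Operations on vectors, including adding a scalar, are coordinatewise. We write $\operatorname{osc}x=\max x-\min x$ and $\Delta_ix=(x_j-x_i)_j$. The error $\varepsilon\le1/2$ is a power of two, and $N$ is the input length plus $\log(1/\varepsilon)$.

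A *sparse number* is a sum of terms $q2^e$, with $q$ rational and $e$ an integer, both written in binary. This is essentially the representation of [8]. Sums and products are computed termwise.

The sign of a sparse number, and its value to relative error $2^{-j}$, are computable in time polynomial in $j$ and its length. Clear denominators and sort by exponent. Cut the list wherever consecutive exponents differ by more than $j+\log\sum|q|$, and add up each block exactly. The first nonzero block dominates the rest.

### New results

**Theorem 1.** Consider an MDP with $n$ states and $K$ transitions, whose probabilities and rewards are fractions of $L$-bit integers. Fix any of the eight kinds of certificate in [1], and let $v$ be the corresponding value vector.

(a) There is a valid certificate with $(1-\varepsilon)v\le x\le(1+\varepsilon)v$ that has an encoding of $O(n\log(nL/\varepsilon))$ bits. A sound checker accepts this encoding in time $O(KL)+K\operatorname{polylog}(KL/\varepsilon)$ on a random-access machine.

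(b) There are Markov chains with $K=O(n)$ and $L=O(1)$, and a state of value $1/2$, such that every certificate for an upper bound below $1$ at that state needs $\Omega(n^2)$ bits when written as a list of fractions.

For a game and a vector $d$ indexed by states, define the matrix
$$M_s(d)_{ab}=\sum_tP(t\mid s,a,b)\,d_t .$$
Let Max's objective be to reach a set $T$ of states. We write mixed actions $p_s,q_s$ as nonzero nonnegative vectors, normalised when played. The following certificates use conditions that go back to Everett [13].

- An *upper certificate* is a pair $(y,q)$ with $y\in[0,1]^S$, $y=1$ on $T$, and $M_s(\Delta_sy)\,q_s\le0$ for all $s\notin T$.
- A *lower certificate* is a pair $(x,p)$ with $x\in[0,1]^S$ and $p_s^\top M_s(\Delta_sx)>0$ for all $s\notin T$ with $x_s>0$.

For MDPs, the first is the upper certificate of [1]. The second replaces the ranking function by strictness.

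Both are sound. Under $q$, the process $y$ is a nonnegative supermartingale until $T$ is reached, so $T$ is reached from $s$ with probability at most $y_s$. Under $p$, the bounded process $x$ has drift bounded away from zero until the play enters $T\cup\{x=0\}$. It therefore enters this set almost surely, and reaches $T$ with probability at least $x_s$.

**Theorem 2 (main result).** Given a concurrent reachability game with rational probabilities, a deterministic algorithm computes lower and upper certificates with $y-x\le\varepsilon$ in time $N^{O(\log(nm))}$. They consist of sparse numbers of polynomial length and can be checked exactly in polynomial time. In particular, $p$ and $q$ are $\varepsilon$-optimal stationary strategies.

**Theorem 3.** The values of concurrent limit-average games and concurrent parity games can be approximated within $\varepsilon$ in deterministic time $N^{O(\log(nm))}\le 2^{O(\log^2N)}$.

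### Method and credit

We store *differences* of values to relative precision. Section 2 shows that this suffices. Its rounding lemma plays the role of the completeness argument in [8]; the existence of polynomial-size certificates for discounted games is their result.

The algorithm builds on the labelling procedure of [10], from which we take the witnesses, the two sweeps and the reweighting of masses. That procedure visits every binary scale, and here there are exponentially many. We add two operations: splitting well-separated coordinates into independent subproblems, and a binary search that skips the scales at which nothing separates. The resulting solver is used twice, once for the states and once for the local matrix games.

Theorem 2 relies only on Shapley's theorem [14] and polynomial-time linear programming. Theorem 3 also uses two published reductions, stated in Section 6. Whether polynomial time is possible remains open.

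## 2. Rounding gaps

The *gaps* of a vector $v\ge0$ are the differences between consecutive elements of $\{0\}\cup\{v_s:s\in S\}$. Given a state $s$ and weights $w_t\ge0$, put
$$U(v)=\sum_t w_t\max(v_t-v_s,0),\qquad D(v)=\sum_t w_t\max(v_s-v_t,0).$$

**Lemma 4.** Let $v\in[0,\infty)^n$ and let $\delta\le1$ be a power of two. There are vectors $v^+,v^-$, with the same ordering and zeros as $v$, whose gaps have at most $1+\log(1/\delta)$ significant bits. Their gaps are those of $v$ multiplied, respectively divided, by factors in $[1+\delta,(1+\delta)^{2n}]$. For all $s$, all weights $w$ and all $\rho\ge0$,
$$\rho+U(v)\le D(v)\ \Longrightarrow\ (1+\delta)(\rho+U(v^+))\le D(v^+),$$
$$\rho+U(v)\ge D(v)\ \Longrightarrow\ \rho+U(v^-)\ge(1+\delta)D(v^-).$$

*Proof.* Number the gaps $1,\dots,k$ from the bottom, where $k\le n$. Every interval $[u,(1+\delta)u]$ with $u>0$ contains a number with at most $1+\log(1/\delta)$ significant bits. So we can obtain such a number by multiplying gap $i$ (for $v^+$) or dividing it (for $v^-$) by some factor in
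$$[(1+\delta)^{2(k-i)+1},\ (1+\delta)^{2(k-i)+2}].$$

Suppose exactly $i$ gaps lie below $v_s$, and put $c=(1+\delta)^{2(k-i)}\ge1$. The factors above $v_s$ are at most $c$, and those below are at least $(1+\delta)c$. Hence
$$\rho+U(v^+)\le c\,(\rho+U(v)),\qquad D(v^+)\ge(1+\delta)c\,D(v),$$
$$\rho+U(v^-)\ge(\rho+U(v))/c,\qquad (1+\delta)D(v^-)\le D(v)/c .$$
Both implications follow. ∎

**Proof of Theorem 1(a).** As in the Bellman operators of [1], target states earn no reward. By completeness [1], the exact vector $v$ extends to a valid certificate. The conditions on the ranking function only compare ranks, so we may assume that its finite values are at most $n$.

Apart from conditions at target states, validity depends on $x$ only through:

- the sets $\{x=0\}$ and $\{x=\infty\}$; and
- the set of state–action pairs that satisfy the Bellman inequality.

Enlarging the last set preserves validity. If a pair involves an infinite entry, its inequality is determined by $\{x=\infty\}$. Otherwise it reads $\rho+U(x)\le D(x)$, or the reverse. Here $w$ is the transition distribution and $\rho$ is the reward, which is zero for reachability.

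Apply Lemma 4 to the finite entries of $v$, with $\delta$ the largest power of two not exceeding $\varepsilon/(4n)$. Then $(1+\delta)^{2n}\le1+\varepsilon$. Take $x=v^+$ for upper bounds and $x=v^-$ for lower bounds.

For reachability with $T\neq\emptyset$, also divide $x$ by its largest entry. This preserves the homogeneous inequalities and gives $x=1$ on $T$. In all cases the certificate is valid. Soundness bounds $x$ by $v$ on one side, and Lemma 4 gives the bound on the other side.

The encoding lists the gaps of $v^\pm$ and, for each state, its level (or $\infty$) and its rank. The finite nonzero entries of $v$ solve a nonsingular linear system given by an optimal memoryless strategy. By Cramer's rule, the gaps lie between $2^{-O(n^2L)}$ and $2^{O(n^2L)}$. So each gap takes $O(\log(nL/\varepsilon))$ bits in floating point.

The checker builds a balanced tree of partial sums of the gaps. Each $|x_t-x_s|$ is then, up to the common normalisation, a sum of $O(\log n)$ tree entries. Thus $\rho+U$ and $D$ are evaluated without subtraction. Interval arithmetic with $O(\log(n/\delta))$-bit mantissas encloses both within relative error $\delta/3$.

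The checker marks a pair if the enclosures, or the pattern of infinite entries, prove its inequality. It then tests the conditions of [1] using marked pairs only, which is sound. By the margin in Lemma 4, every pair that satisfies the inequality for $v$ is marked, so our certificate is accepted. After the input has been read, the work per transition is polylogarithmic. ∎

**Proof of Theorem 1(b).** Take states $-k,\dots,k$, with $\pm k$ absorbing and target $k$. From $0$, move to $\pm1$ with equal probability. From the other states, move towards $0$ with probability $2/3$ and away with probability $1/3$. By symmetry, $0$ has value $1/2$.

Let $x$ be an upper certificate with $x_0<1$, and put $g_i=x_{i+1}-x_i$. The Bellman inequalities say
$$g_i\le2g_{i-1}\ \ (0<i<k),\qquad g_0\le g_{-1},\qquad 2g_i\le g_{i-1}\ \ (-k<i<0).$$
Since $x_k=1>x_0$, we have $g_0>0$. Hence $0<g_{-j}\le2^{j-k}$ for $1\le j\le k$. The denominators of $x_{-j}$ and $x_{-j+1}$ therefore have product at least $2^{k-j}$. Together the denominators have at least $k(k-1)/4$ bits. ∎

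## 3. A labelling procedure that skips scales

### 3.1 A logarithmic coordinate

Fix integers $E\ge1$ and $\kappa\ge2$. Put
$$\eta=2^{-E},\qquad \langle d\rangle=\max(|d|,\eta),\qquad \zeta=2^{-\kappa-1}\eta .$$
Consider the floating-point numbers $\mu2^{e-\kappa}$, with integers $|\mu|\le2^\kappa$ and $e\ge-E$. Enumerate them increasingly as $f(k)$, $k\in\mathbb Z$, with $f(0)=0$. Interpolate $f$ linearly and let $g=f^{-1}$. Both functions are odd. One can compute $f$ on integers, and $\lfloor g\rfloor$ on floating-point numbers, in polynomial time.

The slope of $f$ at $g(d)$ lies between $2^{-\kappa}\langle d\rangle$ and $2^{1-\kappa}\langle d\rangle$. Consequently
$$|d'-d|\le2^{-\kappa-1}\langle d\rangle\ \Longrightarrow\ |g(d')-g(d)|\le1,\tag{1}$$
$$0\le c\le2^{\kappa-2}\ \Longrightarrow\ f(g(d)+c)\le d+c\,2^{2-\kappa}\langle d\rangle.\tag{2}$$

### 3.2 Witnesses

A *system* on a finite set $V$ is a family of oracles $\varphi_i:\mathbb Z^V\to\{+,-\}$, for $i\in V$.

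- A vector $x\in\mathbb R^V$ is *positive at $i$* if $\varphi_i(k)=+$ for every integer vector $k\ge g(\Delta_ix)-2$.
- A vector $y\in\mathbb R^V$ is *negative at $i$* if $\varphi_i(k)=-$ for every integer vector $k\le g(\Delta_iy)+2$.

Both properties are invariant under adding a constant to the vector.

An instance consists of a system, a *pivot* $z\in\mathbb R^V$, a *scale* $R$ that is a power of two, and positive *masses* $\alpha,\beta\in\mathbb Q^V$. The mass of a set is the sum of the masses of its elements. We write $\{z-x\le c\}$ for $\{i:z_i-x_i\le c\}$.

- A *plus witness* is a vector $x\le z$ that is positive throughout its *window* $W=\{z-x\le64R\}$ and has $\alpha(W)\le1$. Its *core* is $\{z-x\le R\}$.
- A *minus witness* is a vector $y\ge z$ that is negative throughout its window $W=\{y-z\le64R\}$ and has $\beta(W)\le1$. Its core is $\{y-z\le R\}$.

A labelling $V\to\{+,-\}$ is *correct* if it is $+$ on the core of every plus witness and $-$ on the core of every minus witness.

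**Proposition 5.** The deterministic procedure $\mathrm{Label}(z,R,\alpha,\beta)$ below returns a correct labelling. For $|V|=n$, $z=0$, $R=2^{E+1}$ and $\alpha=\beta\equiv1/n$, it takes $(n+\kappa+\log E)^{O(\log n)}$ time and oracle queries.

### 3.3 The procedure

At scale $R$, put $r=2^{-14}R$ and $w=64r=R/256$.

**Sweeps.** For $h\in\{3R,9R\}$, the sweep $\mathrm{Down}(z,h,\alpha',\beta')$ starts at $u=z$. It repeatedly calls $\mathrm{Label}(u,r,\alpha',\beta')$ and lowers by $r$ every $u_i>z_i-h$ that is labelled $-$. It returns $u$ when nothing changes.

The sweep $\mathrm{Up}$ is symmetric: it raises coordinates labelled $+$, by at most $h$ in total. A sweep makes $O(|V|)$ calls.

**Zoom.** The operation $\mathrm{Zoom}(z,R)$ computes
$$z'=\mathrm{Down}(z,9R,\alpha,\tfrac87\beta),\qquad z''=\mathrm{Up}(z',9R,\tfrac87\alpha,\beta),$$
$$I^-=\{z'<z-4R\},\qquad I^+=\{z''>z+4R\}.$$
Its outcome is *decided* if $I^-\cup I^+=V$. If it is not decided, it is *wide* when $\operatorname{osc}z''\ge R/4$ and *flat* otherwise.

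**Label.** Write $k_{ij}=\lfloor g(z_j-z_i)\rfloor$.

1. If $\alpha_i\beta_i>1$ for all $i$, return $+$ exactly where $\alpha_i\le1$.
2. If $R\le\zeta$, return the labels $\varphi_i((k_{ij})_j)$.
3. *(Split.)* Suppose $V$ has a partition into nonempty sets $V_1,V_2$ with $z_j-z_i\ge2^{\kappa+7}R$ for all $i\in V_1$, $j\in V_2$. In each $\varphi_i$, fix every argument $j$ from the other part to $k_{ij}$. Label the two parts separately, with the same scale and the restricted pivot and masses, and return the result.
4. Run $\mathrm{Zoom}(z,R)$ and compute a provisional labelling $\tau$.
   - If the outcome is decided, let $\tau\equiv+$.
   - If it is wide, let $\tau=\mathrm{Label}(z'',w,\alpha,\beta)$.
   - *(Jump.)* Suppose it is flat. Call a scale $\rho$ with $\zeta<\rho<R$ *idle* if $\mathrm{Zoom}(0,\rho)$ is flat. Declare $R$ idle and $\zeta$ not idle. By bisection on the exponent, find a non-idle $\rho$ such that $2\rho$ is idle. (This needs no monotonicity.) Let $\tau=\mathrm{Label}(0,\rho,\alpha,\beta)$.

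   Then overwrite $\tau$ by $-$ on $I^-$ and by $+$ on $I^+\setminus I^-$.
5. Put $(\alpha_i',\beta_i')=(\alpha_i/2,\,4\beta_i)$ if $\tau_i=+$, and $(4\alpha_i,\,\beta_i/2)$ otherwise. Compute $z^*=\mathrm{Down}(z,3R,\alpha',\beta')$. Return $+$ exactly on $\{z^*\ge z-R\}$.

### 3.4 Termination and running time

The *level* of a call is the least integer $\ell\ge0$ with $(8/7)^\ell\min_i\alpha_i\beta_i>1$. The initial level is $O(\log n)$, and calls of level $0$ stop in Step 1. Every call made inside a sweep has smaller level.

The other recursive calls keep the masses. Starting from a given call, they form a tree with at most $n-1$ splits. This tree consists of at most $2n-1$ chains of calls linked by Step 4. To bound the length of a chain, let $q=(\operatorname{osc}z)/R$ and note that $|z''-z|\le9R$.

- After a flat outcome, the next call either stops in Step 2 or repeats the zoom that was found not to be flat.
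- After a wide outcome, the next call has $q\ge64$.
- If $q\ge64$, then $\operatorname{osc}z''\ge(q-18)R$, so the outcome is not flat. The next call, if there is one, has ratio at least $256(q-18)\ge2q$.
- If $q\ge n2^{\kappa+7}$, the call does not get past Step 3.

A chain thus has $O(\kappa+\log n)$ calls and at most one jump. A jump uses $O(\log(E+\kappa))$ zooms. So the whole tree makes $O(n^2(\kappa+\log n+\log E))$ calls of smaller level. This proves termination and the bound on the number of calls.

Each call does polynomial work of its own. Scales are stored by their exponents, and masses have $O(\log n)$ bits. Pivots matter only up to translation, so we store the integer vector $(z-\min z)/r$. Its entries are $O(n2^\kappa)$. Indeed, splitting does not increase $q$, a call that passes Step 3 has $q<n2^{\kappa+7}$, and each child of such a call has pivot $0$ or scale at least $2^{-14}R$.

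### 3.5 Correctness

We use induction on the recursion, so we assume that all subcalls are correct.

**Lemma 6.** Let $z'=\mathrm{Down}(z,h,\alpha',\beta')$.

(a) If $x\le z$ is positive on $X=\{z-x\le h+w\}$ and $\alpha'(X)\le1$, then $x\le z'$.

(b) Let $y\ge z$ be negative on $Y=\{y-z\le h+w\}$. There is $s\in[0,h]$ with $y-s\ge z'$ such that either $s=h$, or the set $\{y-s-z'\le w\}\subseteq Y$ has $\beta'$-mass greater than $1$.

The mirror statements hold for $\mathrm{Up}$.

*Proof.* (a) Suppose $x\le u$ at some stage. Since $u\ge z-h$, the window of $x$ at $(u,r)$ lies in $X$, so $x$ is a plus witness there. Coordinates with $u_i-x_i\le r$ are therefore not lowered, and $x\le u$ persists.

(b) Let $s=\min(h,\min_i(y_i-z_i'))$. The stated inclusion holds because $z'\le z$ and $s\le h$. If $s<h$, some $i$ has $z'_i=y_i-s>z_i-h$. The last call of the sweep labelled this $i$ with $+$, so $y-s$ was not a minus witness for that call. Only the mass condition can have failed. ∎

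**Lemma 7.** Let $x$ be a plus witness at $(z,R)$ with window $W$, and run $\mathrm{Zoom}(z,R)$.

(a) We have $x\le z'$. There is $s\in[0,9R]$ with $x'=x+s\le z''$ such that either $s=9R$, in which case we call $x$ *resolved*, or $\alpha\{z''-x'\le w\}>7/8$. Moreover $\{z''-x'\le46R\}\subseteq W$.

(b) Suppose the outcome is flat and $x$ is unresolved. Put $\bar x=x-\max x$. Then $\alpha\{\bar x\ge-R/2\}>7/8$. For every scale $\rho\le R/2$, the vector $\bar x$ is a plus witness at $(0,\rho)$ whose window lies in $W$.

(c) If the outcome is flat, $z=0$ and $\max x=0$, then $x$ is unresolved.

The mirror statements hold for a minus witness $y$, with $y\ge y'=y-s\ge z''$ and $\bar y=y-\min y$.

*Proof.* (a) For $x$, apply Lemma 6(a) to the first sweep and the mirror of Lemma 6(b) to the second. For $y$, apply Lemma 6(b) to the first sweep, and then the mirror of Lemma 6(a) to $y'$. Every set involved lies within $\{z-x\le18R+w\}$, respectively $\{y-z\le18R+w\}$, and hence within the window. The last claim follows from $z-x\le z''-x'+18R$, respectively $y-z\le y'-z''+18R$.

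(b) Each $i$ in the nonempty set $\{z''-x'\le w\}$ satisfies
$$x_i'\ge\max z''-R/4-w\ge\max z''-R/2\ge\max x'-R/2 .$$
This gives the mass bound, and also $\max z''-\max x'\le R/2$. So $\bar x_j\ge-32R$ implies $z''_j-x'_j\le33R$, and then $j\in W$ by (a). The proof for $y$ is symmetric.

(c) If $x$ were resolved, then $\max z''\ge9R$. Flatness would give $I^+=V$, so the outcome would be decided, a contradiction. Likewise, a resolved $y$ with $\min y=0$ would give $\min z''\le-9R$. Then $z'\le z''<-4R$ everywhere, and $I^-=V$. ∎

We now prove that Label is correct. Let $x$ be a plus witness with window $W$, and let $y$ be a minus witness. The two are treated independently.

*Step 1.* An index in the core of $x$ has $\alpha_i\le1$. An index in the core of $y$ has $\beta_i\le1$, hence $\alpha_i>1$.

*Steps 2 and 3.* Since $x\le z$, we have $x_j-x_i\le(z_j-z_i)+(z_i-x_i)$. By (1),
$$z_i-x_i\le2^{-\kappa-1}\langle z_j-z_i\rangle\ \Longrightarrow\ k_{ij}\ge g(x_j-x_i)-2 .$$
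In Step 2 the premise holds for $i$ in the core and all $j$, so $i$ is labelled $+$. In Step 3 it holds for $i\in W$ and $j$ in the other part. So the restrictions of $x$ are plus witnesses for the two subproblems. The same argument applies to $y$.

*Step 4.* Let $X=\{z-x\le4R\}$. We claim that
$$\alpha(X\cap\{\tau=-\})\le1/8.\tag{3}$$
Since $z'\ge x$, the set $X$ misses $I^-$. If the outcome is decided, then $X\subseteq I^+$. If $x$ is resolved, then $z''\ge z+5R$ on $X$, so again $X\subseteq I^+$. In both cases (3) holds.

In the remaining cases it suffices to find a subset of $W$ of mass greater than $7/8$ that the recursive call labels $+$.

- If the outcome is wide, Lemma 7(a) shows that $x'$ is a plus witness at $(z'',w)$. Its core is such a set.
- If the outcome is flat, Lemma 7(b) shows that $\bar x$ is a plus witness at $(0,\rho)$ with window in $W$. We show that its core $\{\bar x\ge-\rho\}$ has mass greater than $7/8$. For $2\rho=R$ this is Lemma 7(b). Otherwise $\bar x$ is also a plus witness at $(0,2\rho)$, and $\mathrm{Zoom}(0,2\rho)$ is flat. By Lemma 7(c), $\bar x$ is unresolved in that zoom. Lemma 7(b), applied to that zoom, gives the bound.

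This proves (3).

For $y$, the set $Y=\{y-z\le4R\}$ misses $I^+$ because $z''\le y$. It lies in $I^-$ if the outcome is decided. It also lies in $I^-$ if $y$ is resolved, since then $z'\le z''\le y-9R$. The other cases are as above, so $\beta(Y\cap\{\tau=+\})\le1/8$.

*Step 5.* By (3), $\alpha'(X)\le\frac12+\frac48=1$, and likewise $\beta'(Y)\le1$. Lemma 6(a) gives $z^*\ge x$, so $z^*\ge z-R$ on the core of $x$. Lemma 6(b) forces $s=3R$, so $z^*\le y-3R\le z-2R$ on the core of $y$. This proves Proposition 5. ∎

## 4. Monotone constraints on differences

Keep $\eta=2^{-E}$ and write $[d]_\delta=d+\delta\langle d\rangle$. Let $C_i\subseteq\mathbb R^V$, for $i\in V$, be upward closed sets. A *weak oracle* receives $i$, a vector $d$ and a power of two $\delta'\le1/2$. It must accept if $d\in C_i$, and it must reject if $[d]_{\delta'}\notin C_i$.

**Theorem 8.** Let $|V|=n$, let $\delta\le1/2$ be a power of two, and put $B=n+\log(1/\delta)+\log E$. With $B^{O(\log n)}$ time and queries to a deterministic weak oracle, one can do one of the following:

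- find $x$ with $\operatorname{osc}x\le2^{E+1}$ and $[\Delta_ix]_\delta\in C_i$ for all $i$; or
- correctly report that no $x$ with $\operatorname{osc}x\le2^E$ has $\Delta_ix\in C_i$ for all $i$.

The queries and the output consist of sparse numbers of length $B^{O(1)}$, with exponents of magnitude at most $E+B^{O(1)}$. Also $\log(1/\delta')\le B^{O(1)}$.

*Proof.* Say that a system *passes* if Label returns all $+$ on $z=0$, $R=2^{E+1}$, $\alpha=\beta\equiv1/n$. We first establish two facts.

(i) *If some $x$ with $\operatorname{osc}x\le R$ is positive everywhere, the system passes.* Indeed, $x-\max x$ is a plus witness with core $V$.

(ii) *If the system passes, there is a vector $y$ such that, for each $i$, some $k\le g(\Delta_iy)+3$ has $\varphi_i(k)=+$.*

To prove (ii), start with $y\equiv65R$. While possible, lower by $\zeta$ some coordinate $y_i>0$ such that the resulting vector is negative at $i$. Negativity at $i$ survives the lowering of other coordinates. The final $y$ is therefore a minus witness, and its core must be empty. So every $y_i$ is positive, and lowering $y_i$ by $\zeta$ gives a vector that is not negative at $i$. With (1), this yields (ii).

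Put $Q=g(2^E)=(E+1)2^\kappa$ and $J=n^2\lceil\log2Q\rceil$. Choose $\kappa=O(B)$ so that $12J+1\le\delta2^{\kappa-2}$. Consider integer matrices $-Q\le l\le u\le Q$, with rows $l_i,u_i$, and an integer $0\le t\le6J$. Let $\mathrm{Sol}(l,u,t)$ be the statement that some $x$ satisfies
$$g(\Delta_ix)+t\ge l_i\quad\text{and}\quad f\big(\min(g(\Delta_ix),u_i)+t\big)\in C_i\qquad\text{for all }i.$$
By (2), the first condition implies $\operatorname{osc}x\le f(Q+t)\le2^{E+1}$.

To test this statement, set $\varphi_i(k)=+$ exactly when $k+t+2\ge l_i$ and the oracle accepts $f(\min(k,u_i)+t+2)$ with $\delta'=2^{-\kappa-1}$. By (1), acceptance implies $f(\min(k,u_i)+t+3)\in C_i$. So (i) and (ii) give
$$\mathrm{Sol}(l,u,t)\ \Longrightarrow\ \text{the test passes}\ \Longrightarrow\ \mathrm{Sol}(l,u,t+6).$$

Start with $l\equiv-Q$, $u\equiv Q$ and $t=0$. An exact solution with oscillation at most $2^E$ establishes $\mathrm{Sol}$ for these values.

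While some $u_{ij}-l_{ij}\ge2$, let $c$ be the rounded midpoint. If $x$ establishes $\mathrm{Sol}(l,u,t)$, it still does so after one of two updates. We can set $l_{ij}:=c$ if $g(x_j-x_i)\ge c$, and $u_{ij}:=c$ otherwise. Test both updates. If neither passes, report that there is no solution. Otherwise adopt one that passes and add $6$ to $t$.

After at most $J$ rounds, $u\le l+1$ and $\mathrm{Sol}(l,u,t)$ holds. Thus $f(u_i+t)\in C_i$ for all $i$, and the difference constraints
$$x_j-x_i\ge f(l_{ij}-t)$$
are feasible. Solve them by the Bellman–Ford algorithm over sparse numbers. The solution has $\operatorname{osc}x\le2^{E+1}$ and $g(\Delta_ix)+2t+1\ge u_i+t$. By (2) and the choice of $\kappa$, we get $[\Delta_ix]_\delta\ge f(u_i+t)$, so $[\Delta_ix]_\delta\in C_i$. ∎

## 5. Matrix games with sparse entries

Our local matrix games have entries with exponentially long binary expansions, so linear programming does not apply directly. Instead we apply Theorem 8 to the logarithms of the probabilities. This is in the spirit of the link between tropical polyhedra and mean-payoff games [15].

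**Lemma 9.** Let $M$ be a matrix of sparse numbers with $m$ rows. Let $\delta\le1$ and $\xi$ be powers of two, with $\xi$ given by its exponent. Let $B$ be the input length plus $\log(1/\delta)$. In time $B^{O(\log m)}$ one can either correctly report $\operatorname{val}M<0$, or find a sparse vector $p>0$ of length $B^{O(1)}$ with
$$p^\top(M+\delta|M|+\xi)\ge0 .$$

*Proof.* Put $A=M+\xi/2$ and $\gamma=\delta/(8m)$. For each row $a$, let $C_a$ be the set of $d\in\mathbb R^m$ for which some $p$ satisfies
$$0\le p\le2^d,\qquad p_a=1,\qquad p^\top A+\gamma\,(2^d)^\top|A|\ge0.\tag{4}$$
These sets are upward closed.

Choose an integer $F\ge1$ of polynomial bit length with $m2^{-F}\max|M|\le\xi/2$. Put $E=\lceil\log(F+1)\rceil$, so that $E\le B^{O(1)}$. Suppose $\operatorname{val}M\ge0$, and add $2^{-F}$ to each entry of an optimal mixed action. The resulting vector $p^*$ has $(p^*)^\top A\ge0$. So $x=\log p^*$ has $\operatorname{osc}x\le2^E$ and $\Delta_ax\in C_a$ for all $a$.

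*The weak oracle.* Since $E$ is polynomial, queries are ordinary rationals of polynomial length. Put $\chi=\delta'2^{-E}$, so that $[d]_{\delta'}\ge d+\chi$. Reject if $d_a<0$.

Otherwise substitute $p_c=2^{d_c}\pi_c$ with $\pi_c\in[0,1]$, for $c\ne a$. Discard zero columns, and divide the inequality of column $b$ by $((2^d)^\top|A|)_b$. It becomes
$$H_{ab}+\sum_{c\ne a}\pi_cH_{cb}+\gamma\ge0,\qquad\text{where all }|H_{cb}|\le1 .$$
Approximate every entry of $H$ from above within $\gamma\chi/(2m)$. Accept if the resulting rational linear program is feasible. This takes polynomial time.

The program is feasible whenever $d\in C_a$. Conversely, a feasible point satisfies (4) with $\gamma(1+\chi/2)$ in place of $\gamma$. Since $2^\chi\ge1+\chi/2$, this shows $d+\chi\in C_a$.

*Recovering $p$.* Apply Theorem 8 with tolerance $2^{-E-1}$. If it reports no solution, then $\operatorname{val}M<0$. Otherwise it gives $x$ with $\Delta_ax+1\in C_a$ for all $a$.

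Put $e=\lceil x\rceil$ and $\omega=2^e$. The integer vector $e-e_a+2$ lies in $C_a$. For this vector, the linear program with $\chi=1$ yields a sparse $p^a\ge0$ with
$$p^a_a=1,\qquad (p^a)^\top A\ge-8\gamma\,\omega^\top|A|/\omega_a .$$
Then $p=\sum_a\omega_ap^a$ satisfies $p\ge\omega$ and $p^\top A\ge-\delta\,\omega^\top|A|\ge-\delta\,p^\top|A|$. This implies the claim. ∎

## 6. Concurrent stochastic games

A *stopping game* has a set $S$ of at most $n$ ordinary states and two terminals $\bot,\top$. Its probabilities are sparse numbers. Every move from $S$ enters a terminal with probability at least $\lambda$, a power of two given by its exponent. The payoff is the probability of reaching $\top$.

By Shapley's theorem [14], the value $v$ satisfies $v_\bot=0$, $v_\top=1$ and $\operatorname{val}M_s(\Delta_sv)=0$ for $s\in S$.

**Proposition 10.** Let $\delta$ be the largest power of two not exceeding $\varepsilon/(70n^2)$. For a stopping game, one can compute sparse $x,y,p,q$ of polynomial length in time $N^{O(\log(nm))}$, with the following properties. The vectors $x,y$ agree with $v$ at the terminals, $v-\varepsilon\le x\le v\le y\le v+\varepsilon$, and for all $s\in S$,
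$$p_s^\top M_s(\Delta_sx-\delta|\Delta_sx|)\ge0,\qquad M_s(\Delta_sy+\delta|\Delta_sy|)\,q_s\le0.\tag{5}$$

*Proof.* It suffices to find $(x,p)$. The pair $(1-y,q)$ is obtained in the same way after exchanging the players and the terminals.

Take $\eta=2^{-E}=\lambda/4$ and $\psi(d)=d-2\delta\langle d\rangle$. The slopes of $\psi$ lie in $[1/2,3/2]$. For a rational parameter $c$, define upward closed sets on $V=S\cup\{\bot,\top\}$ by
$$C_s=\{d:\operatorname{val}M_s(\psi(d))\ge0\},$$
$$C_\top=\{d:\psi(d_\bot)\ge-1\},\qquad C_\bot=\Big\{d:\sum_{s\in S}\psi(d_s)\ge c\Big\}.$$

*The weak oracle.* Membership in $C_\top$ and $C_\bot$ is decided exactly. For $C_s$, apply Lemma 9 to $M=M_s(\psi(d))$, with relative tolerance $\delta'/8$ and absolute tolerance $\delta'\eta/8$. Accept if it returns a vector $p$, as it must when $d\in C_s$. Since $|\psi(d)|\le2\langle d\rangle$,
$$M+\tfrac{\delta'}8(|M|+\eta)\le M_s\big(\psi(d)+\tfrac{3\delta'}8\langle d\rangle\big)\le M_s\big(\psi([d]_{\delta'})\big).$$
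So a returned $p$ proves $[d]_{\delta'}\in C_s$.

*Outputs are certificates.* Run Theorem 8 with tolerance $\delta/4$, and suppose it returns $x$. Translate $x$ so that $x_\bot=0$. Call the oracle on $[\Delta_sx]_{\delta/4}\in C_s$ with $\delta'=\delta/4$, and let $p_s$ be the vector returned. For every real $d$,
$$\psi\big([[d]_{\delta/4}]_{\delta/4}\big)\le\psi\big(d+\tfrac23\delta\langle d\rangle\big)\le d-\delta|d| .$$
This gives the first inequality in (5). Applied to $C_\top$ and $C_\bot$, it also gives $x_\top\le1$ and $\sum_{s\in S}x_s\ge c$.

Raise $x_\top$ to $1$, which preserves (5). Under $p$, the process $x$ is a bounded submartingale and the play stops almost surely. Hence $x\le v$.

*Solutions exist.* Put $\Sigma=\sum_{s\in S}v_s$. We show that an exact solution exists whenever $c\le\Sigma-\varepsilon/2$.

Take $v^-$ from Lemma 4 with parameter $8\delta$, and let $p^*_s$ be an optimal distribution in $M_s(\Delta_sv)$. For each $b$, the weights $w_t=\sum_ap^*_{sa}P(t\mid s,a,b)$ satisfy $U(v^-)\ge(1+8\delta)D(v^-)$. Therefore
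$$(1-2\delta)U(v^-)-(1+2\delta)D(v^-)\ge0 .$$

Obtain $x^*$ by lowering all nonterminal entries of $v^-$ by $\delta$. This raises the differences to both terminals by $\delta$ and leaves the other differences unchanged. So the left side above increases by at least $\lambda\delta/2=2\delta\eta$. Since $\psi(d)\ge d-2\delta|d|-2\delta\eta$, we get $\Delta_sx^*\in C_s$.

Next, $x^*_\top\le1/(1+8\delta)\le1-2\delta$, so the constraint $C_\top$ holds. Finally,
$$\psi(x^*_s)\ge v_s-16(n+2)\delta-3\delta\ge v_s-34n\delta ,$$
so the constraint $C_\bot$ holds. Also $\operatorname{osc}x^*\le2\le2^E$.

*Choosing $c$.* The solver succeeds for $c=-1$ and fails for $c=n+1$. By bisection over multiples of $\varepsilon/2$, find $c$ such that it succeeds at $c$ and fails at $c+\varepsilon/2$. Then $c>\Sigma-\varepsilon$. Together with $x\le v$, this gives $x\ge v-\varepsilon$.

In total there are $N^{O(\log n)}$ oracle calls, each costing $N^{O(\log m)}$. ∎

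### Proof of Theorem 2

Let $\delta$ be as in Proposition 10; it does not depend on $\lambda$. Let $\mu$ be the least positive transition probability. Let $\xi_0$ be the largest power of two not exceeding $\delta\mu/(n+2m+4)$, and put
$$\xi_{j+1}=\xi_j^3,\qquad J=n(m+1),\qquad \lambda=\xi_{J+1}.$$
The exponent of $\lambda$ has polynomially many bits.

Form a stopping game by merging $T$ into $\top$. Each move goes to $\bot$ with probability $\lambda$ and otherwise proceeds as before. Apply Proposition 10, and extend $x$ and $y$ by $1$ on $T$. From now on, $M_s$ and $P$ refer to the original game, and we regard $p_s,q_s$ as normalised.

*The lower certificate.* By (5), $(1-\lambda)\,p_s^\top M_s(\Delta_sx)\ge\lambda x_s$ for $s\notin T$. The right side is positive when $x_s>0$. So $(\max(x,0),p)$ is a lower certificate.

*The upper certificate.* We have $0\le y\le2$. Fix $s\notin T$ and an action $a$, and use the weights $w_t=\sum_bq_{sb}P(t\mid s,a,b)$. Then (5) gives
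$$(1+\delta)U(y)\le D(y)+4\lambda.\tag{6}$$

The gaps of $y$ and the probabilities $q_{sb}$, over all states, are at most $J$ numbers. So one of the $J+1$ intervals $[\xi_{j+1},\xi_j)$, $0\le j\le J$, contains none of them. Find such an interval and put $\xi=\xi_j$.

Replace by zero all gaps and probabilities smaller than $\xi$; they are in fact smaller than $\xi^3$. This gives $y'$ and $q'$. Each $q'_s$ is nonzero because $\xi\le1/m$. Let $U',D'$ be the quantities formed from $y'$ and $q'$, without renormalising. Then
$$U'\le U(y),\qquad D'\ge D(y)-(n+2m)\xi^3 .$$

If $U'=0$, then $U'\le D'$ trivially. Otherwise $U'\ge\mu\xi^2$. Since $\lambda\le\xi^3$, inequality (6) then gives
$$D'\ge U'+\delta\mu\xi^2-(n+2m+4)\xi^3\ge U'.$$
Thus $M_s(\Delta_sy')\,q'_s\le0$ holds exactly for all $s\notin T$.

We have $0\le y'\le y$, and $y'\ge1-n\xi^3\ge1-\delta$ on $T$. Scaling and truncation at $1$ preserve the inequalities. So $y''=\min(1,y'/(1-\delta))$ and $q'$ form an upper certificate, and $y''\le y+2\delta\le x+3\varepsilon$.

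Running the construction with $\varepsilon/4$ gives the stated error. Normalisation is never carried out, since all comparisons can be cross-multiplied. All numbers therefore stay sparse and of polynomial length. Checking the certificates takes polynomially many sign tests on such numbers. ∎

### Proof of Theorem 3

Rescale the rewards so that $r(s,a,b)\in[0,1]$. Given stopping probabilities $\lambda_s$, the discounted payoff of a play is
$$\sum_{k\ge0}r(s_k,a_k,b_k)\,\lambda_{s_k}\prod_{j<k}(1-\lambda_{s_j}).$$
We use two known reductions.

- **Limit-average games.** One can compute in polynomial time an integer $e$, in binary, such that the discounted value with $\lambda_s\equiv2^{-e}$ is within $\varepsilon/2$ of the limit-average value. This is [9, Theorem 3] together with [16], in the form used in [8].
- **Parity games.** One can compute in polynomial time rewards and integers $e_s$, in binary, such that the discounted value with $\lambda_s=2^{-e_s}$ is within $\varepsilon/2$ of the parity value. This is the approximation theorem for limit values in [7], combined with the reduction of [17].

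The discounted value equals the value of the following stopping game. It moves to $\top$ with probability $\lambda_sr(s,a,b)$, to $\bot$ with probability $\lambda_s(1-r(s,a,b))$, and to $t$ with probability $(1-\lambda_s)P(t\mid s,a,b)$. These are sparse numbers of polynomial length. Proposition 10 with error $\varepsilon/2$ completes the proof. ∎
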